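\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\SSupp}{SS}
\DeclareMathOperator{\id}{id}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\ICoh}{\mathsf{IndCoh}}
\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\Dsg}{\mathsf{D}_{\mathrm{sg}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\bL}{\mathbb L}
\newcommand{\bT}{\mathbb T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\lra}{\longrightarrow}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{lema}{Lemma A}
\newtheorem*{lemb}{Lemma B}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Singular supports on algebraic stacks]
{Coherent generators and localization \\
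for singular supports on algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the category of ind-coherent sheaves with singular support
in a given closed conical subset is compactly generated by coherent
complexes, for every quasi-smooth derived algebraic stack in
characteristic zero that is quasi-compact with affine stabilizers.
This answers a question of Arinkin and Gaitsgory, who treated global
complete intersections.
Coherent complexes with a prescribed singular support are constructed
along a smooth stratum using vector gerbes, and are extended across
the boundary by a computation in a relative singularity category.
A localization theorem of the Thomason--Trobaugh type is deduced for
every singular support condition.
The quotient categories of categorical Donaldson--Thomas theory are shown
to satisfy smooth descent up to direct summands, and the thick
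subcategories of coherent complexes stable under tensoring with perfect
complexes are classified.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The \emph{singular support} of a bounded complex of coherent sheaves $F$
on a local complete intersection $Z$ is a closed conical subset of
a certain scheme $\Sing(Z)$ lying over~$Z$.
In coordinates, when $Z$ is cut out by equations $w_1$,~\dots,~$w_r$ in
a smooth scheme, the complex $F$ determines a graded matrix factorization
of the potential $\sum t_iw_i$, and the singular support consists of
the points $(z,t)$ near which this factorization is nontrivial.
The complex is perfect exactly when its singular support lies in the zero
section.
Supports of this kind were studied by Avramov and Buchweitz~\cite{AB};
for the passage to matrix factorizations, see~\cite{Or,Is,BW}.

Arinkin and Gaitsgory~\cite{AG} extended the notion to ind-coherent
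sheaves on quasi-smooth derived stacks, in order to formulate
the geometric Langlands conjecture.
To every closed conical subset $Y\subset\Sing(Z)$ they attach a full
subcategory $\ICoh_Y(Z)\subset\ICoh(Z)$.
Its definition is local in the smooth topology, and gives no way of
producing coherent objects on the whole of~$Z$.
It is shown in~\cite{AG} that $\ICoh_Y(Z)$ is generated by its coherent
objects when $Z$ is a quasi-compact scheme, or a stack presented as
a global complete intersection~\cite[Corollaries~9.2.7--9.2.8]{AG}.
The question whether this holds for general quasi-compact stacks was left
open there.

The natural setting for the question is that of \emph{QCA stacks},
i.~e., quasi-compact stacks with affine stabilizers.
For these, Drinfeld and Gaitsgory~\cite{DG} proved that the ambient
category $\ICoh(Z)$ is compactly generated.
The question about the subcategories reappeared in Toda's categorical
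Donaldson--Thomas theory~\cite{To}, where the categories of interest can
be defined either as global Verdier quotients or by gluing local ones.
Compact generation is what one needs to compare the two definitions, and
Toda established it for stacks with a good moduli space.
When $Y$ is the zero section, one is asking about generation by perfect
complexes, a subject treated in~\cite{HR2,AHR,La}.
The results just listed use a global presentation of the stack, or its
regularity, or reductivity of the stabilizers of closed points.

In this paper we answer the question affirmatively for all quasi-smooth
QCA stacks in characteristic zero and all~$Y$.
No embedding into a smooth stack is assumed, the stabilizers are arbitrary
affine groups, and there need not be enough vector bundles.

Our starting point is the approach of Efimov and Positselski~\cite{EP} to
matrix factorizations on singular schemes.
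They work with coherent factorizations in place of locally free ones.
The coherent ones form a relative singularity category, for which
the Thomason--Trobaugh--Neeman localization theory is
available~\cite[Theorems~1.10 and~2.7]{EP}.
The locally free ones are then recognized by their vanishing in another
singularity category, and are glued by means of coherent
corrections~\cite[Section~3.2]{EP}.

We treat the objects with singular support in $Y$ in the same way.
Such an object, given on an open substack, is first extended as a coherent
complex with no condition on its singular support.
The failure of the condition is measured by the image of the extension in
the quotient category $\ICoh(Z)/\ICoh_Y(Z)$.
This image is concentrated on the boundary, and we cancel it using two
coherent complexes supported there.
As in Thomason's theorem~\cite{TT,Th}, what extends is the direct sum of
the object and its shift.

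This reduces the problem to sheaves supported on a smooth stratum
$S\subset Z$.
On a scheme, one would now use the Koszul complex of the equations of~$S$.
On a stack, there may be no vector bundle in which to write these
equations.
We construct a substitute by obstruction theory.
There are finitely many obstructions, and all of them come from
the cohomology of $S$ in degrees at least two.
Such classes vanish on gerbes banded by vector bundles, and in
characteristic zero the direct images from these gerbes preserve
coherence.

Section~1 collects the facts we use about singular supports and contains
the extension theorem.
The case of a smooth stratum is treated in Section~2.
In Section~3 we prove the main theorem and derive three consequences:
a localization theorem, smooth descent for the quotient categories, and
a classification of thick subcategories.
The latter extends Stevenson's classification for complete intersection
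schemes~\cite{St} to all quasi-smooth QCA stacks.

\section{Singular Supports and Relative Singularity Categories}

\subsection{Ind-coherent sheaves} \label{indcoh}
We work over an algebraically closed field $k$ of characteristic zero.
A \emph{stack} is a derived algebraic stack locally almost of finite type
over~$k$, in the sense of~\cite{DG}.
It is \emph{QCA} if it is quasi-compact and the stabilizers of its
geometric points are affine.
A morphism is \emph{quasi-smooth} if its cotangent complex is perfect of
Tor-amplitude $\ge-1$, and a stack is quasi-smooth if it is so over~$k$.
The cotangent and tangent complexes of $Z$ are denoted by $\bL_Z$
and~$\bT_Z$.
A \emph{chart} is a smooth morphism $V\to Z$ from an affine derived
scheme.

All categories are stable $\infty$-categories, all functors are derived,
and $\Hom$ is the complex of morphisms.
A functor is \emph{continuous} if it preserves infinite direct sums.
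A class of objects \emph{generates} the smallest stable subcategory
containing it and closed under such sums.

Let $\Coh(Z)\subset\QCoh(Z)$ be the category of \emph{coherent complexes},
i.~e., complexes with bounded coherent cohomology.
The category $\ICoh(Z)$ is the limit, over the charts, of
the ind-completions of the categories $\Coh(V)$.
It is a module over $\QCoh(Z)$.
The bounded below parts of $\ICoh(Z)$ and $\QCoh(Z)$ are identified,
compatibly with direct images under quasi-compact schematic morphisms and
inverse images under morphisms of finite Tor-dimension~\cite{Ga}.
We use $*$-pull-backs throughout.
For a quasi-smooth morphism they differ from the $!$-pull-backs
of~\cite{AG} by tensoring with a shifted line bundle.

Let $j\colon U\to Z$ be an open substack of a QCA stack, with
complement~$T$.
The functor $j^*$ has a continuous, fully faithful right adjoint $j_*$,
which commutes with restriction to charts and satisfies the projection
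formula.
We write $\ICoh_T(Z)$ for the kernel of $j^*$, and $\Gamma_TM$ for
the fiber of $M\to j_*j^*M$.

\begin{prop}
Let $Z$ be a QCA stack. \par
\textup{(a)} The category $\ICoh(Z)$ is compactly generated, and its
compact objects are the coherent complexes. \par
\textup{(b)} The functor of global sections on $\QCoh(Z)$ is continuous.
Direct images of quasi-coherent complexes under morphisms of QCA stacks
satisfy base change and the projection formula. \par
\textup{(c)} The category $\ICoh_T(Z)$ is generated by the direct images
of coherent sheaves from the reduced substack~$T$.
\end{prop}

\begin{proof}
Part~(a) is \cite[Theorem~3.3.5 and Proposition~3.4.2]{DG}, and part~(b)
is \cite[Theorem~1.4.2 and Corollary~1.4.5]{DG}.
By~(a), the category in~(c) is generated by the objects $\Gamma_TC$ with
$C$ coherent.
Such an object is bounded, and its cohomology sheaves are unions of
coherent subsheaves supported on~$T$.
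Each of the latter has a finite filtration whose quotients are sheaves on
the reduced substack.
\end{proof}

We will also use the theorems of Neeman~\cite{N1} and Thomason~\cite{Th}
in the following form.
Let $\mathsf C$ be compactly generated, and let
$\mathsf T\subset\mathsf C$ be generated by a set of compact objects with
the thick closure~$\mathsf A$.
Then $\mathsf T\cap\mathsf C^c=\mathsf A$, and every object of $\mathsf T$
is a filtered colimit of objects of~$\mathsf A$.
The category $\mathsf C/\mathsf T$ is compactly generated, and its compact
objects form the idempotent completion of $\mathsf C^c/\mathsf A$.
A compact object $K$ of $\mathsf C/\mathsf T$ comes from $\mathsf C^c$ if
and only if its class in $K_0$ does.
In particular, $K\oplus K[1]$ always comes from~$\mathsf C^c$.

\subsection{Singular supports} \label{supports}
For a quasi-smooth stack $Z$, one sets $\Sing(Z)=\Spec\Sym H^1(\bT_Z)$,
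the relative spectrum over the classical truncation of~$Z$.
By a \emph{cone} we mean a closed subset $Y\subset\Sing(Z)$ invariant
under dilations.
The part of $Y$ lying over a locally closed subset $T\subset Z$ is denoted
by~$Y_T$.

A morphism $f\colon Z'\to Z$ of quasi-smooth stacks induces a map
$$
\Sing(f)\colon\Sing(Z)\times_ZZ'\lra\Sing(Z').
$$
It is a closed embedding when $f$ is quasi-smooth, and an isomorphism when
$f$ is smooth.
For quasi-smooth $f$, we denote by $f^*Y$ the image of $Y\times_ZZ'$.
For a chart $V$ we write $Y_V$ instead.

On a chart $V$, the graded ring of functions on $\Sing(V)$, with linear
functions placed in degree~$2$, acts on the identity functor
of~$\ICoh(V)$.
So an object $M$ has a localization $M_\fp$ at every homogeneous
prime~$\fp$, which depends continuously on~$M$.
The category $\ICoh_Y(Z)$ consists of the objects such that
$(M|_V)_\fp=0$ for all charts $V$ and all $\fp\notin Y_V$.
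It suffices to check this on a covering family of charts.
We put $\Coh_Y(Z)=\Coh(Z)\cap\ICoh_Y(Z)$.

For a coherent complex $F$, the primes with $(F|_V)_\fp\ne0$ define a cone
$\SSupp(F)$, its \emph{singular support}.
On a chart, the cofiber of the action of a homogeneous function $a$ on $F$
has the singular support $\SSupp(F)\cap\{a=0\}$.
The singular support of the skyscraper sheaf at a closed point of a chart
is the whole fiber over that point.
We refer to \cite{BIK1} and \cite[Sections~2--6]{AG} for these facts.

\begin{prop}
Let $Z$ be a quasi-smooth QCA stack and $Y\subset\Sing(Z)$ be a cone. \par
\textup{(a)} The embedding $\ICoh_Y(Z)\to\ICoh(Z)$ has a continuous right
adjoint $\Gamma_Y$, which commutes with smooth pull-backs.
Both $\ICoh_Y(Z)$ and its right orthogonal are stable under the action
of $\QCoh(Z)$. \par
\textup{(b)} For a closed subset $T\subset Z$, one has
$\ICoh_{Y_T}(Z)=\ICoh_Y(Z)\cap\ICoh_T(Z)$. \par
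\textup{(c)} If $Y$ is the zero section, then $\ICoh_Y(Z)$ is equivalent
to $\QCoh(Z)$, and $\Coh_Y(Z)$ is the category of perfect complexes. \par
\textup{(d)} Suppose $Z$ is a scheme and $g\colon Z'\to Z$ is
a quasi-smooth morphism from a quasi-compact scheme.
Then $g^*$ takes $\ICoh_Y(Z)$ into $\ICoh_{g^*Y}(Z')$, and $g_*$ takes
$\ICoh_{g^*Y}(Z')$ into $\ICoh_Y(Z)$.
\end{prop}

\begin{proof}
For parts~(a--c), see \cite[Sections~4 and~8.2]{AG}.
Part~(d) is the case of \cite[Proposition~7.1.3]{AG} in which $\Sing(g)$
is injective.
\end{proof}

Applying part~(d) on charts, we see that for an open embedding
$j\colon U\to Z$ the functor $j_*$ takes $\ICoh_{Y_U}(U)$ into
$\ICoh_Y(Z)$.

\subsection{Relative singularity categories} \label{relative}
Let $Z$ be a quasi-smooth QCA stack and $Y$ be a cone.
We call the Verdier quotient
$$
\Dsg(Z,Y)=\Coh(Z)/\Coh_Y(Z)
$$
the \emph{singularity category relative to~$Y$}.
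For the zero section it is the usual singularity category.
For a Cartier divisor in a local complete intersection scheme $X$, with
$Y$ the image of $\Sing(X)$, it is the relative singularity category
of~\cite[Section~2.1]{EP}; cf.~\cite[Section~7]{AG}.
This comparison will not be used.

The large version $\ICoh(Z)/\ICoh_Y(Z)$ is an analogue of Krause's stable
derived category~\cite{Kr} and of its relative form
in~\cite[Section~2.10]{EP}.
We identify it with the right orthogonal to $\ICoh_Y(Z)$.
The projection onto it is the continuous functor $L_Y$ in the triangle
$$
\Gamma_YM\lra M\overset{\eta_M}{\lra}L_YM.
$$
A coherent complex belongs to $\Coh_Y(Z)$ if and only if $L_Y$
annihilates it.

Let us say that the pair $(Z,Y)$ \emph{has enough coherent objects} if
$\Coh_Y(Z)$ generates $\ICoh_Y(Z)$.
Coherent complexes being compact, this means that no nonzero object of
$\ICoh_Y(Z)$ is right orthogonal to $\Coh_Y(Z)$.

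In the next lemma and theorem, $j\colon U\to Z$ is an open substack with
complement~$T$.

\begin{lem}
Assume that $(Z,Y_T)$ has enough coherent objects.
Let $C$ be a coherent complex on $Z$ such that $j^*C\in\Coh_{Y_U}(U)$.
Then there exist coherent complexes $A$ and $B$ supported on $T$, and
morphisms
$$
C\overset{a}{\lra}B\overset{s}{\longleftarrow}A\overset{b}{\lra}C,
$$
such that $L_Y(s)$ is invertible and $L_Y(b)L_Y(s)^{-1}L_Y(a)=\id$.
\end{lem}

\begin{proof}
Write $L=L_Y$.
The object $j_*j^*C$ belongs to $\ICoh_Y(Z)$, so the morphism
$L\Gamma_TC\to LC$ is invertible.
By Proposition~\ref{indcoh}(c), the object $\Gamma_TC$ is a filtered
colimit of coherent complexes supported on~$T$.
Since $L$ is continuous and $C$ is compact, there is such a complex $A$,
with morphisms $b\colon A\to C$ and $\phi\colon C\to LA$, for which
$L(b)\phi=\eta_C$.

The functor $\Gamma_Y$ commutes with $j^*$, so $\Gamma_YA$ is supported
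on~$T$.
It therefore belongs to $\ICoh_{Y_T}(Z)$, and by assumption it is
a filtered colimit of objects $P_\alpha\in\Coh_{Y_T}(Z)$.
Thus $LA$ is the filtered colimit of the cofibers of the morphisms
$P_\alpha\to A$.
Using compactness of $C$ again, we factorize $\phi$ as
$C\overset{a}{\to}B\overset{t}{\to}LA$, where $B$ is one of these
cofibers.

The complex $B$ is coherent and supported on~$T$.
The natural morphism $s\colon A\to B$ has its fiber in $\Coh_Y(Z)$, so
$L(s)$ is invertible.
From $ts=\eta_A$ we get $L(t)=L(s)^{-1}$.
It remains to apply $L$ to the equation $L(b)ta=\eta_C$.
\end{proof}

\subsection{Extension theorem} \label{extension}
The lemma says that, in the relative singularity category, $C$ is a direct
summand of a complex supported on the boundary.
We now cancel this summand.

\begin{thm}
Assume that $(Z,Y_T)$ has enough coherent objects. \par
\textup{(a)} For any $C\in\Coh(Z)$ such that $j^*C\in\Coh_{Y_U}(U)$, there
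exists $C'\in\Coh_Y(Z)$ with $j^*C'\simeq j^*C\oplus j^*C[1]$. \par
\textup{(b)} If $(U,Y_U)$ also has enough coherent objects, then so does
$(Z,Y)$.
\end{thm}

\begin{proof}
Part~(a): in the notation of Lemma~\ref{relative}, let $C'$ be the cofiber
of the morphism
$$
\begin{pmatrix}a&s\\0&b\end{pmatrix}\colon\ C\oplus A\lra B\oplus C.
$$
After $L_Y$ is applied, the entry $s$ becomes invertible.
Eliminating it leaves the endomorphism
$-L_Y(b)L_Y(s)^{-1}L_Y(a)=-\id$ of $L_YC$.
So the whole matrix becomes invertible, and $C'\in\Coh_Y(Z)$.
Over $U$ the complexes $A$ and $B$ vanish, and the matrix reduces to
the zero endomorphism of~$j^*C$.

Part~(b): let $M\in\ICoh_Y(Z)$ be right orthogonal to $\Coh_Y(Z)$.
Then it is right orthogonal to $\ICoh_{Y_T}(Z)$.
This category contains $\Gamma_TM$, because $j_*j^*M\in\ICoh_Y(Z)$.
Hence $\Hom(\Gamma_TM,\Gamma_TM)=\Hom(\Gamma_TM,M)=0$, and
$M\simeq j_*j^*M$.

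Let $K\in\Coh_{Y_U}(U)$.
By Proposition~\ref{indcoh} and the Neeman--Thomason theorem, one has
$K\oplus K[1]\simeq j^*C$ for a coherent complex $C$ on~$Z$.
By part~(a), the object $K$ is a direct summand of $j^*C'$ with
$C'\in\Coh_Y(Z)$.
Now $\Hom(j^*C',j^*M)=\Hom(C',M)=0$.
So $j^*M$ is right orthogonal to $\Coh_{Y_U}(U)$, and it vanishes.
\end{proof}

\section{Neighborhoods of Smooth Strata}

\subsection{Basic stacks} \label{basic}
We call a stack \emph{basic} if it is smooth of finite type over $k$ and
admits a quasi-affine morphism to $BGL_n$ for some~$n$.
A basic stack $S$ is QCA.
One has $\ICoh(S)=\QCoh(S)$, and all coherent complexes on $S$ are
perfect.

\begin{lem}
\textup{(a)} Any nonempty reduced classical QCA stack contains a nonempty
basic open substack. \par
\textup{(b)} Vector bundles generate $\QCoh(S)$ for any basic stack~$S$.
Moreover, for any $F\in\Coh(S)$ and $m\in\mathbb Z$ there is a vector
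bundle $P$ with a morphism $P[-m]\to F$ that is surjective on the $m$-th
cohomology sheaves.
\end{lem}

\begin{proof}
A Noetherian stack with affine stabilizers is stratified by quotients of
quasi-affine schemes by general linear groups
\cite[Proposition~2.6]{HR1} (this refines
\cite[Proposition~3.5.9]{Kre}).
Part~(a) follows by generic smoothness.

For part~(b), let $h\colon S\to BGL_n$ be quasi-affine.
The counit $h^*h_*F\to F$ is surjective on all cohomology sheaves, as this
is true for the structure morphism of a quasi-affine scheme.
In particular, $h_*$ is conservative.
Every object of $\QCoh(BGL_n)$ is a direct sum of shifts of
finite-dimensional representations.
Both assertions follow, the second one by choosing a large enough finite
subsum of $h_*F$.
\end{proof}

\subsection{Split stacks} \label{split}
Given a vector bundle $N$ on a basic stack $S$, consider the quasi-smooth
QCA stack
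$$
G=G(S,N)=\Spec_S\Sym(N[1]).
$$
It comes with a projection to $S$ and a section $\iota\colon S\to G$,
which identifies $S$ with the classical truncation of~$G$.
One has $\Sing(G)=\Spec_S\Sym(N^\vee)$.

Put $\cB=\Sym(N^\vee[-2])$, a sheaf of commutative DG-algebras on $S$ with
zero differential.
Koszul duality \cite[Sections~5.1 and~9.1]{AG} provides
a $\QCoh(S)$-linear equivalence between $\ICoh(G)$ and the category of
quasi-coherent DG-modules over~$\cB$.
Coherent complexes correspond to perfect DG-modules.
The subcategory $\ICoh_Y(G)$ corresponds to the DG-modules whose
cohomology is supported set-theoretically in~$Y$.
In other words, we are dealing with graded matrix factorizations of
the zero potential.

The following lemma is a form of the known result for global complete
intersections.
The residue field argument is that of \cite{N2,BIK2}.

\begin{lem}
\textup{(a)} Every cone $Y\subset\Sing(G)$ is the singular support of
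a coherent complex. \par
\textup{(b)} For any $F\in\Coh(G)$, the objects $E\otimes F$, where $E$
runs over the vector bundles on $S$, generate $\ICoh_{\SSupp(F)}(G)$. \par
In particular, every pair $(G,Y)$ has enough coherent objects.
\end{lem}

\begin{proof}
Part~(a): by Lemma~\ref{basic}(b), the ideal of $Y$ is generated by
the images of finitely many morphisms $E_d\to\Sym^d(N^\vee)$ from vector
bundles.
The Koszul complex of the morphism
$\bigoplus_dE_d[-2d]\otimes\cB\to\cB$ is a perfect DG-module with
the support~$Y$.

Part~(b): view $F$ as a perfect DG-module.
Let $M$ be a DG-module with the support in $\SSupp(F)$, right orthogonal
to all the objects $E\otimes F$.
Since vector bundles generate $\QCoh(S)$, we have
$F^\vee\otimes_\cB M=0$.
Suppose $M\ne0$, and pass to a chart on which $M$ is nonzero and $N$ is
trivial.
Then $\cB$ becomes a graded polynomial ring over a regular ring.

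Let $\fp$ be minimal among the homogeneous primes with
$H^*(M)_\fp\ne0$, and let $\kappa$ be the graded residue field at~$\fp$.
It is resolved by the Koszul complex of a homogeneous regular sequence in
the homogeneous localization~$\cB_\fp$.
The elements of this sequence act locally nilpotently on $H^*(M)_\fp$, so
$\kappa\otimes_\cB M\ne0$.
Since $\fp\in\SSupp(F)$ and $H^*(F)$ is finitely generated, Nakayama's
lemma gives $\kappa\otimes_\cB F\ne0$.
All DG-modules over $\kappa$ are free.
Hence $\kappa\otimes_\cB F^\vee\otimes_\cB M\ne0$, a contradiction.
\end{proof}

\subsection{Vector gerbes} \label{gerbes}
Let $S$ be a basic stack, and let
$$
0\lra E\lra P_1\lra P_0\lra\cO_S\lra0
$$
be an exact sequence of vector bundles.
Denote by $A\subset P_0$ the preimage of the section~$1$.
This is an affine bundle over $S$, on which $P_1$ acts by translations.
We call the morphism $[A/P_1]\to S$ a \emph{vector gerbe}.
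Over a chart $V$ of $S$ on which $E$ is trivial of rank $e$, it is
isomorphic to $V\times B\mathbb G_a^e\to V$.
A finite composition of vector gerbes is called a \emph{tower}.

\begin{lema}
Let $\pi\colon S'\to S$ be a tower over a basic stack. \par
\textup{(a)} The stack $S'$ is basic.
The morphism $\pi$ is smooth, and it is a homeomorphism after any base
change. \par
\textup{(b)} The functor $\pi_*$ preserves coherence.
The thick closure of the objects $\pi_*\pi^*F$, with $F\in\Coh(S)$, is
the whole of $\Coh(S)$. \par
\textup{(c)} There is a morphism $q\colon S''\to S'$, composed of finitely
many torsors under vector bundles, such that $\pi q$ is affine.
\end{lema}

\begin{proof}
Part~(a): we can assume that $S'=[A/P_1]$.
The second assertion is then clear from the local description.
The stack $S'$ is affine over the classifying stack $B_SP_1$, which
parametrizes the extensions $0\to P_1\to W\to\cO\to0$.
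The bundle $W$ defines a morphism $B_SP_1\to S\times BGL_{r+1}$, where $r$
is the rank of $P_1$ (on a connected component of~$S$).
Its fiber is the scheme of pairs of maps $P_1\to W\to\cO$ forming a short
exact sequence.
This scheme is locally closed in a vector bundle, so the morphism is
quasi-affine.
It remains to note that $BGL_n\times BGL_{r+1}\to BGL_{n+r+1}$ is affine.

Part~(b): in characteristic zero, a coherent sheaf on
$V\times B\mathbb G_a^e$ is a coherent sheaf on $V$ with $e$ commuting
nilpotent endomorphisms.
Its direct image is the Koszul complex of these endomorphisms.
This proves the first assertion.

In particular, the complex $R=\pi_*\cO_{S'}$ is perfect.
It locally contains $\cO_S$ as a direct summand, since $\pi$ has local
sections.
If $M\in\QCoh(S)$ is right orthogonal to all the objects
$\pi_*\pi^*F=R\otimes F$, then $R^\vee\otimes M=0$, and so $M=0$.
Thus these compact objects generate $\QCoh(S)$, and their thick closure is
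$\Coh(S)$.

Part~(c): proceed by induction.
Suppose $S'=[A/P_1]$ is a vector gerbe over a shorter tower $S_1$, for
which $S_1''\to S_1$ has been constructed.
Put $S''=A\times_{S_1}S_1''$.
This stack is affine over $S_1''$, hence over~$S$.
The morphism $S''\to A$ is a composition of torsors under vector bundles,
and $A\to S'$ is such a torsor.
\end{proof}

The next lemma is an instance of the familiar principle that a class in
$H^2$ vanishes on the gerbe it defines.

\begin{lemb}
Let $F$ be a coherent complex on a basic stack $S$ with the cohomology
sheaves in degrees $\le-2$.
Then for any morphism $\alpha\colon\cO_S\to F$ there is a vector gerbe
$\pi\colon S'\to S$ such that $\pi^*\alpha=0$.
\end{lemb}

\begin{proof}
Let $K$ be the fiber of~$\alpha$; then $H^0(K)=\cO_S$.
By Lemma~\ref{basic}(b), we can choose a morphism $P_0\to K$ from a vector
bundle that is surjective on~$H^0$.
Denote its fiber by $K_1$, and choose $P_1\to K_1$ with the same property.
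The sequence $P_1\to P_0\to\cO_S\to0$ is exact, so it defines a vector
gerbe $\pi\colon S'\to S$.
By construction, the augmentation $\varepsilon\colon[P_1\to P_0]\to\cO_S$
of the two-term complex factorizes through~$K$.
Hence $\alpha\varepsilon=0$.

The torsor $A\to S'$ corresponds to an extension
$0\to\pi^*P_1\to W\to\cO_{S'}\to0$.
The equivariant embedding $A\subset P_0$ gives a map $W\to\pi^*P_0$ which
extends the differential and lies over the identity of~$\cO_{S'}$.
So the morphism
$$
\cO_{S'}\simeq[\pi^*P_1\to W]\lra\pi^*[P_1\to P_0]
$$
is a section of $\pi^*\varepsilon$.
It follows that $\pi^*\alpha=0$.
\end{proof}

\subsection{Quasi-smooth neighborhoods} \label{neighborhoods}
The morphism constructed below is our replacement for the Koszul complex
of the equations of a stratum.

\begin{thm}
Let $Z$ be a quasi-smooth QCA stack and $i\colon S\to Z$ be a basic closed
substack.
Then there exist a tower $\pi\colon S'\to S$, a vector bundle $N$ on $S$,
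and a quasi-smooth morphism
$$
f\colon G=G(S',\pi^*N)\lra Z
$$
such that $f\iota\simeq i\pi$.
\end{thm}

\begin{proof}
The complex $i^*\bT_Z$ has no cohomology in degrees above~$1$.
By Lemma~\ref{basic}(b), there is a vector bundle $N$ with a morphism
$N^\vee[-1]\to i^*\bT_Z$ surjective on~$H^1$.
The dual morphism
$$
\delta\colon i^*\bL_Z\lra N[1]
$$
is injective on the cohomology $H^{-1}$ of the fibers at all points.

For a tower $\pi\colon S'\to S$, consider the Postnikov truncations
$$
G_l(S')=\Spec_{S'}\textstyle\bigoplus_{m\le l}\Lambda^m\pi^*N[m]
=G_l(S)\times_SS'
$$
of the stack $G(S',\pi^*N)$.
The embedding $G_{l-1}(S')\to G_l(S')$ is a square-zero extension with
the ideal $\Lambda^l\pi^*N[l]$ \cite[Section~7.4.1]{Lu}.
For $l=1$ this extension is trivial.
So $\delta$ defines a morphism $f_1\colon G_1(S)\to Z$ extending~$i$.

Let $l\ge2$.
Suppose we have a tower $\pi\colon S'\to S$ and a morphism
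$f_{l-1}\colon G_{l-1}(S')\to Z$ extending the pull-back of~$f_1$.
By deformation theory \cite[Chapter~1]{GR}, this morphism extends to
$G_l(S')$ if and only if an obstruction class
$\pi^*i^*\bL_Z\to\Lambda^l\pi^*N[l+1]$ vanishes.
The formation of this class commutes with base change along any further
tower.
We can rewrite it as a morphism
$$
\alpha\colon\cO_{S'}\lra\pi^*(i^*\bT_Z\otimes\Lambda^lN)[l+1].
$$
The target has its cohomology sheaves in degrees $\le-l\le-2$.
By Lemma~B, the class $\alpha$ vanishes after one more vector gerbe is
added to the tower.
Pulling $f_{l-1}$ back to the new tower and extending it, we
obtain~$f_l$.

When $l$ reaches the rank of $N$, we have a morphism $f\colon G\to Z$.
The projection to $S'$ gives a splitting
$\iota^*\bL_G\simeq\bL_{S'}\oplus\pi^*N[1]$.
The component of $\iota^*f^*\bL_Z\to\iota^*\bL_G$ in the second summand
depends only on the restriction of $f$ to $G_1(S')$, and is equal
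to~$\pi^*\delta$.
Therefore $f^*\bL_Z\to\bL_G$ is injective on the cohomology $H^{-1}$ of
all the fibers.
Both complexes being perfect of Tor-amplitude $\ge-1$, so is their
cofiber~$\bL_{G/Z}$.
\end{proof}

\begin{rem}
It matters here that the gerbes are built over $S$ and never have to be
lifted to a neighborhood of $S$ in~$Z$.
Even vector bundles do not lift in general.
For example, let $H$ be the scheme $\mathbb G_a^2\times\mathbb G_m$ over
$k[\epsilon]/(\epsilon^2)$ with the group law
$$
(x,y,c)(x',y',c')=\bigl(x+x',\,y+y',\,cc'(1+\epsilon xy')\bigr).
$$
The stack $BH$ is quasi-smooth and QCA.
The central element $(0,0,1+\epsilon)$ is a commutator, so it acts with
determinant~$1$ on every weight component of a vector bundle on~$BH$.
Thus the central $\mathbb G_m$ acts trivially on all vector bundles.
\end{rem}

\subsection{Inverse and direct images} \label{images}
We keep the notation of Theorem~\ref{neighborhoods}.

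\begin{prop}
\textup{(a)} The functors $f^*$ and $f_*$ preserve coherence.
Hence they extend to a pair of continuous adjoint functors between
$\ICoh(Z)$ and $\ICoh(G)$. \par
\textup{(b)} For any cone $Y\subset\Sing(Z)$, the functor $f^*$ takes
$\ICoh_Y(Z)$ into $\ICoh_{f^*Y}(G)$, and $f_*$ takes $\Coh_{f^*Y}(G)$ into
$\Coh_Y(Z)$. \par
\textup{(c)} The objects $f_*F$, with $F\in\Coh(G)$, generate
$\ICoh_S(Z)$.
\end{prop}

\begin{proof}
Part~(a): a quasi-smooth morphism has finite Tor-dimension, so $f^*$
preserves coherence.
A coherent complex on $G$ is a finite iterated extension of shifts of
sheaves $\iota_*F$, with $F$ coherent on~$S'$.
The complex $f_*\iota_*F=i_*\pi_*F$ is coherent by
Lemma~\ref{gerbes}.A(b).
The adjunction passes to the ind-completions by
Proposition~\ref{indcoh}(a).

Part~(b): let $V$ be a chart of $Z$ and $V'$ be a chart of $G\times_ZV$.
The morphism $g\colon V'\to V$ is quasi-smooth.
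One has $(f^*M)|_{V'}\simeq g^*(M|_V)$, since both sides are continuous in
$M$ and agree on coherent complexes.
So the first assertion follows from Proposition~\ref{supports}(d).

For the second one, we have to get around the fact that $f$ need not be
schematic.
Take $q\colon S''\to S'$ as in Lemma~\ref{gerbes}.A(c), and let
$\tilde q\colon G''\to G$ be its pull-back along the projection
$G\to S'$.
For a torsor $\rho$ under a vector bundle, the relative de~Rham complex
$\rho_*\Omega^\bullet_\rho$ is a finite flat resolution of the structure
sheaf of the base.
Hence any coherent complex $F$ on the base is a finite iterated extension
of shifts of the bounded complexes
$\rho_*(\rho^*F\otimes\Omega^m_\rho)$.
Apply this successively to the torsors composing~$\tilde q$.
We find that any $F\in\Coh_{f^*Y}(G)$ is a finite iterated extension of
objects $\tilde q_*F''$ with $F''\in\Coh_{(f\tilde q)^*Y}(G'')$.

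The morphism $f\tilde q$ is quasi-smooth.
It is affine, because its classical truncation $i\pi q$ is.
Applying Proposition~\ref{supports}(d) on charts, we see that the bounded
complexes $(f\tilde q)_*F''$ belong to $\ICoh_Y(Z)$.
Therefore so does $f_*F$.

Part~(c): the objects in question are supported on $S$, and they include
$i_*\pi_*\pi^*F$ for all $F\in\Coh(S)$.
It remains to use Lemma~\ref{gerbes}.A(b) and
Proposition~\ref{indcoh}(c).
\end{proof}

\begin{cor}
Let $Z$ be a quasi-smooth QCA stack and $Y$ be a cone lying over a basic
closed substack $S\subset Z$.
Then $(Z,Y)$ has enough coherent objects.
\end{cor}

\begin{proof}
Put $Y'=f^*Y$.
For $F\in\Coh(G)$, consider the triangle
$$
f_*\Gamma_{Y'}F\lra f_*F\lra f_*L_{Y'}F.
$$
By Lemma~\ref{split} and part~(b) of the Proposition, its first term
belongs to the subcategory generated by $\Coh_Y(Z)$.
Its third term is right orthogonal to $\ICoh_Y(Z)$, by adjunction and
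the same part~(b).
Hence the first term is $\Gamma_Yf_*F$.

The functor $\Gamma_Y$ is continuous, and it is the identity on
$\ICoh_Y(Z)\subset\ICoh_S(Z)$.
So part~(c) shows that the objects $\Gamma_Yf_*F$ generate $\ICoh_Y(Z)$.
\end{proof}

\section{Compact Generation, Localization, and Thick Subcategories}

\subsection{Main theorem} \label{main}
We can now put the two constructions together.

\begin{thm}
Let $Z$ be a quasi-smooth QCA stack over an algebraically closed field of
characteristic zero, and let $Y\subset\Sing(Z)$ be a closed conical
subset.
Then the category $\ICoh_Y(Z)$ is compactly generated, and its compact
objects are the coherent complexes with singular support in~$Y$.
\end{thm}

\begin{proof}
By Proposition~\ref{indcoh}(a) and Neeman's theorem, it suffices to show
that $(Z,Y)$ has enough coherent objects.
We argue by Noetherian induction on a closed subset $W\subset Z$ over
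which $Y$ lies.
If $W$ is empty, then $\ICoh_Y(Z)=0$.

Otherwise, give $W$ the reduced structure and use Lemma~\ref{basic}(a) to
choose a nonempty basic open substack $S\subset W$.
Put $T=W\setminus S$ and $U=Z\setminus T$.
The pair $(Z,Y_T)$ has enough coherent objects by the induction
assumption.
The cone $Y_U$ lies over $S$, which is closed in~$U$.
So $(U,Y_U)$ has enough coherent objects by Corollary~\ref{images}.
It remains to apply Theorem~\ref{extension}(b).
\end{proof}

\begin{rem}
The assumption on the characteristic cannot be dropped.
In positive characteristic, the category of quasi-coherent complexes on
the smooth stack $B\mathbb G_a$ has no nonzero compact
objects~\cite{HNR}.
\end{rem}

In the rest of the paper, $Z$ is a quasi-smooth QCA stack and
$Y\subset\Sing(Z)$ is a cone.

\subsection{Localization} \label{localization}
The following assertions include the analogue, for an arbitrary singular
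support condition, of the localization theorem for coherent
factorizations~\cite[Theorem~1.10]{EP}.

\begin{cor}
\textup{(a)} The category $\ICoh(Z)/\ICoh_Y(Z)$ is compactly generated,
and its compact objects form the idempotent completion of $\Dsg(Z,Y)$.
\par
\textup{(b)} For any open substack $U\subset Z$ with complement $T$,
the restriction functor
$$
\Coh_Y(Z)/\Coh_{Y_T}(Z)\lra\Coh_{Y_U}(U)
$$
is fully faithful.
An object $K$ belongs to its image if and only if its class belongs to
the image of $K_0(\Coh_Y(Z))$; this is always true for $K\oplus K[1]$.
\par
\textup{(c)} The category $\QCoh(Z)$ is generated by perfect complexes.
\end{cor}

\begin{proof}
Part~(a) follows from Theorem~\ref{main} and Neeman's theorem.
In part~(b), the functor $j^*\colon\ICoh_Y(Z)\to\ICoh_{Y_U}(U)$ has
the fully faithful right adjoint $j_*$ and the kernel $\ICoh_{Y_T}(Z)$.
Theorem~\ref{main} applies to all three categories, so we can use
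the Neeman--Thomason theorem.
Part~(c) is the case of the zero section; see
Proposition~\ref{supports}(c).
\end{proof}

\subsection{Smooth descent} \label{descent}
The categories $\Dsg(Z,Y)$ are the Donaldson--Thomas categories attached
in~\cite{To} to the open subsets $\Sing(Z)\setminus Y$.
The next corollary says that the global quotient agrees, up to direct
summands, with the category glued from the local quotients.
That such a comparison follows from compact generation was observed
in~\cite{To}.
A bar denotes the idempotent completion.

\begin{cor}
The restriction functor
$$
\overline{\Dsg(Z,Y)}\lra\lim\nolimits_V\overline{\Dsg(V,Y_V)},
$$
where the limit is taken over the charts of $Z$ and the smooth morphisms
between them, is an equivalence of categories.
\end{cor}

\begin{proof}
Let $\mathsf S(Z)$ be the right orthogonal to $\ICoh_Y(Z)$, and similarly
for the charts.
By Proposition~\ref{supports}(a), one has
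$\mathsf S(Z)=\lim_V\mathsf S(V)$.
In view of Corollary~\ref{localization}(a), the restriction functors
preserve compactness.
So we only have to show that an object $M\in\mathsf S(Z)$ whose
restrictions to the charts are compact is itself compact.

Let $M'\in\mathsf S(Z)$, and let $g\colon V'\to V$ be a smooth morphism of
charts.
By the projection formula and compactness of $M|_V$,
\begin{align*}
\Hom(M|_{V'},M'|_{V'})
&\simeq\Hom\bigl(M|_V,\,g_*\cO_{V'}\otimes M'|_V\bigr)\\
&\simeq\cO(V')\otimes_{\cO(V)}\Hom(M|_V,M'|_V).
\end{align*}
Thus the complexes $\Hom(M|_V,M'|_V)$ form an object of $\QCoh(Z)$, which
depends continuously on~$M'$.
Its global sections are $\Hom(M,M')$.
The assertion now follows from Proposition~\ref{indcoh}(b).
\end{proof}

\subsection{Thick subcategories} \label{thick}
Let us call a thick subcategory of $\Coh(Z)$ a \emph{thick submodule} if
it is stable under tensoring with perfect complexes.

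\begin{thm}
\textup{(a)} Every cone in $\Sing(Z)$ is the singular support of
a coherent complex. \par
\textup{(b)} For any $F\in\Coh(Z)$, the smallest thick submodule
containing $F$ is $\Coh_{\SSupp(F)}(Z)$. \par
\textup{(c)} Singular supports provide a bijection between the thick
submodules of $\Coh(Z)$ and those subsets of $\Sing(Z)$ that are unions of
cones.
\end{thm}

\begin{proof}
Part~(a): stratify $Z$ by smooth substacks, and let $C$ be the direct sum
of the structure sheaves of their closures.
On a chart, the thick closure of $C$ contains the skyscraper sheaves at
all closed points.
Hence $\SSupp(C)=\Sing(Z)$.

Given a cone $Y$, choose a chart $V$ covering $Z$ and a generic point
$\fp$ of~$Y_V$.
Taking successive cofibers of homogeneous generators of $\fp$ acting on
$C|_V$, we obtain a coherent complex $K$ whose singular support is
the closure of~$\fp$.
Since $K=\Gamma_{Y_V}K$, this complex belongs to the thick closure of
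$(\Gamma_YC)|_V$.
So the latter object has a nonzero localization at~$\fp$.
By Theorem~\ref{main}, the object $\Gamma_YC$ is a filtered colimit of
objects of $\Coh_Y(Z)$.
One of them must have $\fp$ in its singular support.
It remains to take the direct sum over the generic points of~$Y_V$.

Part~(b): put $Y=\SSupp(F)$.
It suffices to show that the objects $Q\otimes F$, with $Q$ perfect,
generate $\ICoh_Y(Z)$.
Suppose that a nonzero object $M\in\ICoh_Y(Z)$ is right orthogonal to
them.
Since $F$ is compact, Corollary~\ref{localization}(c) gives
\begin{equation}\label{vanishing}
\Hom(F,\,Q\otimes M)=0\qquad\text{for all }Q\in\QCoh(Z).
\end{equation}
By the projection formula, this property is inherited by the restrictions
to open substacks.
Let $W$ be a minimal closed subset on which $M$ is supported, and
$S\subset W$ be a nonempty basic open substack.
Removing $W\setminus S$ from $Z$, we can assume that $S$ is closed and
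$M\ne0$ is supported on~$S$.

Take $f\colon G\to Z$ as in Theorem~\ref{neighborhoods}.
By Proposition~\ref{images}(b) for the zero section, $f_*$ preserves
perfect complexes.
For perfect $Q$ on $G$ there is an isomorphism
$f_*(Q\otimes f^*M)\simeq f_*Q\otimes M$.
Indeed, both sides are continuous in $M$, and for coherent $M$ this is
Proposition~\ref{indcoh}(b).
So \eqref{vanishing} shows that $f^*M$ is right orthogonal to
$E\otimes f^*F$ for all vector bundles $E$ on~$S'$.

The perfect complex $R=f_*\cO_G$ has the support exactly $S$, as it is
an algebra mapping to $i_*\pi_*\cO_{S'}$.
On a chart, $R$ therefore has the same thick closure as the Koszul complex
of a system of equations of~$S$.
(This is the Hopkins--Neeman theorem~\cite{N2}.
It holds on a derived affine scheme with bounded structure sheaf, because
restriction to the classical truncation is conservative.)
It follows that
$$
R\otimes M\ne0\qquad\text{and}\qquad\SSupp(R\otimes F)=Y_S.
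$$
The first relation shows that $f^*M\ne0$.

We have $\SSupp(f^*F)\subset f^*Y$.
By Lemma~\ref{gerbes}.A(a), one can write $\SSupp(f^*F)=f^*Y_1$ for
a cone $Y_1$ lying over~$S$.
Then $R\otimes F=f_*f^*F$ belongs to $\Coh_{Y_1}(Z)$ by
Proposition~\ref{images}(b), and so $Y_S\subset Y_1$.
Thus $\SSupp(f^*F)=f^*Y$, and $f^*M\in\ICoh_{\SSupp(f^*F)}(G)$.
Lemma~\ref{split}(b) now gives $f^*M=0$, a contradiction.

Part~(c): to a thick submodule $\mathsf A$ one assigns the union $\Sigma$
of the singular supports of its objects.
Every union of cones arises in this way by part~(a).
Suppose $\SSupp(C)\subset\Sigma$.
The cone $\SSupp(C)$ has finitely many generic points, so it is contained
in $\SSupp(F)$ for a single $F\in\mathsf A$.
Then $C\in\mathsf A$ by part~(b).
Hence $\Sigma$ determines~$\mathsf A$.
\end{proof}

\begin{rem}
Corollary~\ref{localization}(b) concerns the thick submodules
corresponding to closed subsets.
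It should be compared with the failure of localization for locally free
matrix factorizations found in \cite[Section~3.3]{EP}.
There one considers the complexes on an affine complete intersection whose
direct images to a singular ambient hypersurface are perfect.
These form a thick submodule that is not generated by a single object.
By the Theorem, it corresponds to a union of cones that is not closed.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AHR}
J.~Alper, J.~Hall, D.~Rydh.
A Luna \'etale slice theorem for algebraic stacks.
\emph{Ann.\ of Math.} \textbf{191} (2020).

\bibitem{AG}
D.~Arinkin, D.~Gaitsgory.
Singular support of coherent sheaves and the geometric Langlands
conjecture.
\emph{Selecta Math.} \textbf{21} (2015).

\bibitem{AB}
L.~Avramov, R.-O.~Buchweitz.
Support varieties and cohomology over complete intersections.
\emph{Invent.\ Math.} \textbf{142} (2000).

\bibitem{BIK1}
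D.~Benson, S.~Iyengar, H.~Krause.
Local cohomology and support for triangulated categories.
\emph{Ann.\ Sci.\ \'Ecole Norm.\ Sup.} \textbf{41} (2008).

\bibitem{BIK2}
D.~Benson, S.~Iyengar, H.~Krause.
Stratifying triangulated categories.
\emph{J.~Topology} \textbf{4} (2011).

\bibitem{BW}
J.~Burke, M.~Walker.
Matrix factorizations in higher codimension.
\emph{Trans.\ Amer.\ Math.\ Soc.} \textbf{367} (2015).

\bibitem{DG}
V.~Drinfeld, D.~Gaitsgory.
On some finiteness questions for algebraic stacks.
\emph{Geom.\ Funct.\ Anal.} \textbf{23} (2013).

\bibitem{EP}
A.~Efimov, L.~Positselski.
Coherent analogues of matrix factorizations and relative singularity
categories.
\emph{Algebra Number Theory} \textbf{9} (2015).

\bibitem{Ga}
D.~Gaitsgory.
Ind-coherent sheaves.
\emph{Moscow Math.~J.} \textbf{13} (2013).

\bibitem{GR}
D.~Gaitsgory, N.~Rozenblyum.
\emph{A study in derived algebraic geometry}, vol.~II.
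Amer.\ Math.\ Soc., 2017.

\bibitem{HNR}
J.~Hall, A.~Neeman, D.~Rydh.
One positive and two negative results for derived categories of algebraic
stacks.
\emph{J.~Inst.\ Math.\ Jussieu} \textbf{18} (2019).

\bibitem{HR1}
J.~Hall, D.~Rydh.
Algebraic groups and compact generation of their derived categories of
representations.
\emph{Indiana Univ.\ Math.~J.} \textbf{64} (2015).

\bibitem{HR2}
J.~Hall, D.~Rydh.
Perfect complexes on algebraic stacks.
\emph{Compositio Math.} \textbf{153} (2017).

\bibitem{Is}
M.~U.~Isik.
Equivalence of the derived category of a variety with a singularity
category.
\emph{Internat.\ Math.\ Res.\ Notices} (2013).

\bibitem{Kr}
H.~Krause.
The stable derived category of a Noetherian scheme.
\emph{Compositio Math.} \textbf{141} (2005).

\bibitem{Kre}
A.~Kresch.
Cycle groups for Artin stacks.
\emph{Invent.\ Math.} \textbf{138} (1999).

\bibitem{La}
P.~Lank.
Perfect generation for regular algebraic stacks.
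Preprint arXiv:2601.04053.

\bibitem{Lu}
J.~Lurie.
\emph{Higher algebra}. 2017.

\bibitem{N1}
A.~Neeman.
The connection between the $K$-theory localization theorem of Thomason,
Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel.
\emph{Ann.\ Sci.\ \'Ecole Norm.\ Sup.} \textbf{25} (1992).

\bibitem{N2}
A.~Neeman.
The chromatic tower for $D(R)$.
\emph{Topology} \textbf{31} (1992).

\bibitem{Or}
D.~Orlov.
Triangulated categories of singularities and equivalences between
Landau--Ginzburg models.
\emph{Sbornik Math.} \textbf{197} (2006).

\bibitem{St}
G.~Stevenson.
Subcategories of singularity categories via tensor actions.
\emph{Compositio Math.} \textbf{150} (2014).

\bibitem{Th}
R.~Thomason.
The classification of triangulated subcategories.
\emph{Compositio Math.} \textbf{105} (1997).

\bibitem{TT}
R.~Thomason, T.~Trobaugh.
Higher algebraic $K$-theory of schemes and of derived categories.
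\emph{The Grothendieck Festschrift}, vol.~III, Birkh\"auser, 1990.

\bibitem{To}
Y.~Toda.
\emph{Categorical Donaldson--Thomas theory for local surfaces}.
Lecture Notes in Math.\ 2350, Springer, 2024.

\end{thebibliography}

\end{document}
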